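\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\kg}{\mathfrak{k}} \nc{\lgo}{\mathfrak{l}} \nc{\tg}{\mathfrak{t}}
\nc{\ug}{\mathfrak{u}} \nc{\qg}{\mathfrak{q}} \nc{\ag}{\mathfrak{a}} \nc{\cg}{\mathfrak{c}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\ZZ}{\mathbb{Z}} \nc{\im}{\mathrm{i}}
\nc{\p}{\partial} \nc{\pb}{\bar\partial} \nc{\la}{\langle} \nc{\ra}{\rangle}
\nc{\eca}{\mathcal{E}} \nc{\dca}{\mathcal{D}} \nc{\jca}{\mathcal{J}}
\nc{\gca}{\mathcal{G}} \nc{\hca}{\mathcal{H}} \nc{\nca}{\mathcal{N}}
\nc{\tr}{\operatorname{tr}} \nc{\Ad}{\operatorname{Ad}} \nc{\Aut}{\operatorname{Aut}}
\nc{\kil}{\operatorname{B}} \nc{\MA}{\operatorname{MA}} \nc{\Ent}{\operatorname{Ent}}
\nc{\Rea}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
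\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Pluriclosed metrics and their flow on compact homogeneous complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all pluriclosed metrics, invariant or not, on every compact homogeneous complex manifold and on a class of quotients that contains all compact Bismut flat manifolds up to finite covers. On these spaces the pluriclosed flow exists for exactly the time conjectured by Streets and Tian. On a compact Bismut flat manifold it converges to a Bismut flat metric from any initial metric. On a flag manifold, the normalized flow converges exponentially to a K\"ahler-Einstein metric whenever the initial class is proportional to $c_1$. This covers every pluriclosed metric on projective spaces and Grassmannians.
\end{abstract}

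\maketitle
\tableofcontents

\section{Introduction}

A Hermitian metric with fundamental form $\omega=g(J\cdot,\cdot)$ is {\it pluriclosed} when $\p\pb\omega=0$. This condition is preserved by the {\it pluriclosed flow} $\p_t\omega=-(\rho^B)^{1,1}$, where $\rho^B$ is the Bismut Ricci form \cite{ST1}. Streets and Tian conjectured that on a compact manifold the flow exists as long as the Aeppli class $[\omega(0)]-2\pi t\,c_1$ contains a metric \cite[Conjecture 5.2]{ST2}. The basic non-K\"ahler examples are bi-invariant Hermitian metrics on compact Lie groups, which are Bismut flat.

The following results are the closest to ours.
\begin{enumerate}[(a)]
\item Lauret and Montedoro \cite{LM} classified the left and $\Ad(T)$-invariant pluriclosed metrics on a compact semisimple Lie group with maximal torus $T$. Up to scaling on each simple factor, they agree with the Killing metric on $\tg$ (see also \cite{FG}), and their coefficients on the root spaces satisfy $x_{\alpha+\alpha'}=x_\alpha+x_{\alpha'}-1$.
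\item On a compact Bismut flat manifold $(M,\omega_\flat)$, the flow converges to a Bismut flat metric provided that $[\p\omega(0)]=[\p\omega_\flat]$ in $H^{2,1}_{\pb}$ \cite[Theorem 1.2]{GJS}. Barbaro \cite{Bar} removed this hypothesis for semisimple groups and left open the case of infinite fundamental group.
\item Lauret \cite{Lau} treated manifolds with a transitive {\it compact} group of biholomorphisms (cf.\ \cite{FGV}). He computed $H^{1,1}_A$, classified the pluriclosed ones, and obtained convergence of the flow on all compact Lie groups.
\item Streets \cite{Str3} proved the existence conjecture on K\"ahler manifolds, along with convergence theorems of Aubin-Yau and Calabi-Yau type.
\end{enumerate}

In this paper, manifolds are connected and {\it homogeneous} only means that the biholomorphism group is transitive. We also allow quotients which are not homogeneous. Let $Y=K/L$ be a flag manifold, where $K=K_1\times\dots\times K_m$ is compact and simply connected and each simple factor $K_i$ acts nontrivially. Given a connected abelian complex Lie group $U$ and a homomorphism $\gamma:L\to U$, we form the holomorphic principal bundle $P=K\times_LU$ over $Y$. A {\it C-quotient} is a compact manifold $\Gamma\backslash P$, where $\Gamma\subset K\times U$ acts freely and properly discontinuously. Every compact Bismut flat manifold is finitely covered by one (Lemma \ref{flat}).

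A $J$-invariant inner product $h$ on the Lie algebra $\ug$ of $U$ is called {\it admissible} if
\begin{equation}\label{adm}
\gamma^*h=-(z_1\kil_1+\dots+z_m\kil_m)|_{\lgo}\qquad\mbox{for some } z_1,\dots,z_m\geq0,
\end{equation}
where $\kil_i$ is the Killing form of $K_i$. In that case $P=F\times N$, where $F$ is a flag manifold, $N$ is covered by a Lie group, and $h$ extends to a Bismut flat metric $\omega_h$ on $N$ (Lemma \ref{split}).

\begin{theorem}\label{A}
Let $M$ be a compact homogeneous complex manifold or a C-quotient. Then $M$ carries a pluriclosed metric if and only if it is a C-quotient with an admissible inner product. In that case, the pluriclosed metrics on $M$ are exactly the positive forms
\begin{equation}\label{form}
\omega=\omega_F+\omega_h+(da)^{1,1},
\end{equation}
where $\omega_F$ is an invariant K\"ahler metric on $F$, $h$ is admissible and $a$ is any real $1$-form on $M$. The pair $(\omega_F,h)$ is determined by $\omega$.
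\end{theorem}

This contains (a), see Corollary \ref{left}. When a compact group acts transitively, the theorem is essentially in \cite{Lau}; the other cases are new.

All invariant K\"ahler metrics on $F$ have the same Ricci form $\rho_F>0$. We set
$$
t_*:=\sup\{t:\omega_F-t\rho_F>0\},
$$
which is infinite only if $F$ is a point.

\begin{theorem}\label{B}
The pluriclosed flow starting at \eqref{form} has maximal interval $[0,t_*)$, as the Streets-Tian conjecture predicts. If $F$ is a point, then it converges to a Bismut flat metric.
\end{theorem}

When $N$ is a point, this is a case of (d). When $F$ is a point, it follows from Theorem \ref{A} and (b). Neither result applies if both factors are present, as in $\CC P^n\times\mathrm{SU}(3)$. The first application settles the case left open in \cite{Bar}.

\begin{corollary}\label{C}
On any compact Bismut flat manifold, the pluriclosed flow converges to a Bismut flat metric from every initial metric. On these manifolds and on those of Theorem \ref{A}, every pluriclosed metric with $\rho^B=0$ is Bismut flat.
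\end{corollary}

Our last theorem describes the singularity at $t_*$ on flag manifolds.

\begin{theorem}\label{D}
Let $\omega(0)$ be a pluriclosed metric on a flag manifold $F$ whose Aeppli class is proportional to $c_1(F)$. Then $\omega(t)/(t_*-t)$ converges smoothly to a K\"ahler-Einstein metric as $t\to t_*$, exponentially fast in $s=-\log(t_*-t)$. If $b_2(F)=1$, this holds for every pluriclosed initial metric.
\end{theorem}

For K\"ahler initial metrics, the convergence is a case of the theorem of Perelman and Tian-Zhu \cite{TZ}. Huang and Zhu \cite{HZ} treat torus-invariant generalized K\"ahler metrics of symplectic type on toric Fano manifolds. We know of no earlier proof for arbitrary pluriclosed data. Our argument does not use Perelman's estimates. It rests on a monotone quantity built from Calabi-Yau potentials of solutions to the conjugate heat equation (Lemma \ref{mono}).

\begin{remark}
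We do not determine the behavior at $t_*$ when $\omega_F$ is not proportional to $\rho_F$, nor when both $F$ and $N$ have positive dimension.
\end{remark}

\section{Hermitian geometry of C-quotients}

Let $\kg=\lgo\oplus\qg$ be the reductive decomposition of $Y$. The group $K\times U$ acts transitively on $P$, with $T_oP=\qg\oplus\ug$ and $J=J_\qg+J_\ug$. The isotropy group fixes $\ug$ pointwise and has no nonzero fixed vector in $\qg$. The projection onto $\ug$ is an invariant connection $\vartheta$. Its curvature $\Theta=d\vartheta=-\gamma_*([\cdot,\cdot]_\lgo)$ is a form of type $(1,1)$ on $Y$. In a basis of $\ug^{1,0}$, the components of $\vartheta$ are $(1,0)$-forms with
\begin{equation}\label{conn}
\p\vartheta^j=0,\qquad \pb\vartheta^j=\Theta^j.
\end{equation}

\begin{lemma}\label{tits}
A compact homogeneous complex manifold $M$ with a pluriclosed metric $\omega$ is a C-quotient with $\Gamma$ trivial.
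\end{lemma}

\begin{proof}
Write $M=A/H$ with $A$ a connected complex Lie group. By the Tits fibration theorem (\cite{Tit}, \cite[\S3.5]{Akh}), the normalizer $R$ of $H^0$ is connected and $Y=A/R$ is a flag manifold. The compact fiber $R/H$ is parallelized by the Lie algebra $\cg$ of $R/H^0$.

The vector fields in $\cg$ are holomorphic and commute with those in $\bar\cg$. They preserve the volume form of the parallelism, since their divergences are constant and have integral zero. For $V,W\in\cg$, the function $\p\pb\omega(V,W,\bar V,\bar W)$ equals $\pm\omega([V,W],\overline{[V,W]})$ plus derivatives along $\cg\oplus\bar\cg$. Integrating over the fiber gives $[V,W]=0$. Thus $U:=R/H$ is a complex torus and $M\to Y$ is a principal $U$-bundle.

The simple factors of a Levi subgroup of $A$ that act nontrivially on $Y$ have a compact form $K$, which we take simply connected and which is transitive on $Y$. Hence $M=K\times_LU$, with $\gamma$ the composition $L\to R\to U$. The complex structure commutes with the isotropy action, so it preserves $\qg$ and $\ug$.
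\end{proof}

\begin{lemma}\label{flat}
A compact Bismut flat manifold is finitely covered by a C-quotient with $\gamma$ injective.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{WYZ}, a finite cover is $(G\times\RR^k)/\ZZ^k$. Here $G$ is compact and simply connected, $J$ is left-invariant, and $\ZZ^k$ acts by isometries on $G$ and by translations on $\RR^k$. The structure $J$ is attached to a maximal torus $T\subset G$ and a choice of positive roots \cite{Pit}, so $G\times\RR^k=G\times_TU$ with $U=T\times\RR^k$. A subgroup of finite index of $\ZZ^k$ acts on $G$ by maps $x\mapsto yxy'$. Since $J$ is preserved, $\Ad(y')$ preserves the sum of the positive root spaces, which is the derived algebra of the $(1,0)$-subalgebra. Therefore $y'\in T$.
\end{proof}

We use the notation of \S\ref{app} for the torsion $\tau$.

\begin{lemma}\label{split}
Let $h$ be admissible, and let $K_F$ and $G$ be the products of the $K_i$ with $z_i=0$ and $z_i>0$, respectively.
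\begin{enumerate}[{\rm (i)}]
\item $L=L_F\times T$ with $T$ a maximal torus of $G$, and $P=F\times N$ with $F=K_F/L_F$ and $N=G\times_TU$. This splitting does not depend on $h$.
\item The invariant metric $g_h$ on $N$ given by $h$ on $\ug$ and by $-z_i\kil_i$ on $\qg\cap\kg_i$ is pluriclosed and Bismut flat.
\item Let $\ag\subset\ug$ be the orthogonal complement of $\gamma_*\tg$, and let $\tilde X$ be the vector field on $N$ generated by $X_0\in(\ggo\oplus\ag)^c$. Then $X:=\tilde X^{1,0}$ and $\hat\mu:=-g_h(\tilde X,\cdot)^{1,0}$ satisfy $\p_{\bar l}\hat\mu_k=X^i\hat\tau_{ik\bar l}$, where $\hat\tau$ is the torsion of $g_h$. At each point, $X_0\mapsto(X,\hat\mu)$ is an isometry onto $T^{1,0}\oplus\Lambda^{1,0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{adm}, $\ker\gamma_*=\lgo\cap\kg_F$. This kernel contains $[\lgo,\lgo]$ and $L$ is connected, which proves (i).

The orbit map $G\times\ag\to N$ is a covering. It pulls $J$ back to a left-invariant complex structure, and $g_h$ to the bi-invariant metric $-\sum z_i\kil_i+h|_\ag$. Such a pair is pluriclosed and Bismut flat (see \cite{WYZ}), so (ii) holds.

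For left-invariant $(1,0)$-fields $V,W,Z$ on $G\times\ag$, the formula for $d\omega_h$ gives $\hat\tau(V,W,\bar Z)=g_h([V,W],\bar Z)$. In the left trivialization, $\tilde X$ is $X_x:=\Ad(x^{-1})X_0$. Hence
$$
\pb\hat\mu(\bar Z,W)=g_h([\bar Z,X_x],W)+g_h(X_x,[\bar Z,W]^{1,0})
=g_h(X_x^{1,0},[W,\bar Z])=\hat\tau(X,W,\bar Z).
$$
The last assertion follows from $\hat\mu=-g_h(\tilde X^{0,1},\cdot)$.
\end{proof}

\section{Pluriclosed metrics}

For real $(1,1)$-forms on $M=\Gamma\backslash P$, we write $\omega\equiv\omega'$ if $\omega-\omega'=(da)^{1,1}$ for a real $1$-form $a$ on $M$. The group $U$ acts on $M$ preserving a Hermitian metric, so the closure $\mathcal T$ of its image in $\Aut(M)$ is a compact torus. The next lemma is of the kind proved in \cite{Kle}.

\begin{lemma}\label{aver}
If $\p\pb\omega=0$, then $\omega\equiv\bar\omega$, where $\bar\omega$ is the average of $\omega$ over $\mathcal T$.
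\end{lemma}

\begin{proof}
Each $Z\in\ug^{1,0}$ is a holomorphic vector field. So $\mathcal L_Z=\p\iota_Z+\iota_Z\p$ and $\iota_Z$ anticommutes with $\pb$, and the conjugate statements hold for $\bar Z$. For any $\p\pb$-closed form $\eta$ we get
$$
\mathcal L_Z\mathcal L_{\bar Z}\eta=\p\,\iota_Z\mathcal L_{\bar Z}\eta+\pb\,\iota_Z\p\,\iota_{\bar Z}\eta .
$$
Thus $\mathcal L_Z\mathcal L_{\bar Z}$ vanishes on the finite dimensional $\mathcal T$-module $H^{1,1}_A(M)$. On the weight space of $\im\lambda$, $\lambda\in\ug^*$, it acts as $-|\lambda(Z)|^2$. Hence $\mathcal T$ acts trivially on $H^{1,1}_A(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $h$ is admissible, then $\omega_F+\omega_h$ descends to $M$, and every positive form \eqref{form} is pluriclosed.

Conversely, let $\omega$ be a pluriclosed metric. By Lemmas \ref{tits} and \ref{aver}, we can assume that $M=\Gamma\backslash P$ and that $\omega$ is $U$-invariant. On invariant forms, $\iota_Z$ and $\iota_{\bar Z}$ commute with $\p\pb$ for $Z\in\ug^{1,0}$. So $\omega(Z,\bar Z)$ is a pluriharmonic function on $Y$, hence constant, and $\omega$ restricts to a fixed inner product $h$ on $\ug$. In an $h$-unitary basis,
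$$
\omega=\omega'+\im\sum_j\left(\vartheta^j\wedge\bar\vartheta^j+\eta^j\wedge\bar\vartheta^j+\vartheta^j\wedge\bar\eta^j\right),
$$
where $\omega'$ and the $(1,0)$-forms $\eta^j$ live on $Y$.

From $\p\pb\iota_{\bar Z}\omega=0$ and \eqref{conn} we obtain $\p\pb\eta^j=0$. Since $h^{2,0}(Y)=h^{0,1}(Y)=0$, it follows that $\eta^j=\p f^j$. Taking $f^j$ of mean zero makes it $\Gamma$-invariant. Now $\eta^j\wedge\bar\vartheta^j=\p(f^j\bar\vartheta^j)-f^j\bar\Theta^j$, so
$$
\omega\equiv\omega''+\im\sum_j\vartheta^j\wedge\bar\vartheta^j
$$
for some $\Gamma$-invariant form $\omega''$ on $Y$. Applying $\p\pb$ shows that $\sum\Theta^j\wedge\bar\Theta^j$ is exact on $Y$.

Up to a nonzero factor, this is the Chern-Weil form of the quadratic form $\gamma^*h$ for the bundle $K\to Y$. By Borel's theorem \cite{Bor}, the kernel of $S^2(\lgo^*)^L\to H^4(Y,\RR)$ consists of the restrictions of the invariant quadratic forms on $\kg$. As $\gamma^*h\geq0$, we conclude that $h$ is admissible.

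Therefore $\omega\equiv\omega_h+\eta$, where $\eta$ is a $\Gamma$-invariant pluriclosed form on $Y=F\times G/T$. By the $\p\pb$-lemma, $\eta=\eta_0+(da)^{1,1}$ with $\eta_0$ closed and $K$-invariant. We make $a$ invariant under $\Gamma$ by averaging over the closure of the image of $\Gamma$ in $K$. The form $\eta_0$ is the sum of closed invariant forms $\omega_F$ on $F$ and $\eta_1$ on $G/T$. Since $\gamma_*$ is injective on $\tg$, we have $\eta_1=d(\lambda\circ\vartheta)$ for some $\lambda\in\ug^*$. This proves \eqref{form}.

Finally, restrict \eqref{form} to a slice $F\times\{y\}\subset P$ and average over $K_F$. The result is $\omega_F$, because $F$ has no nonzero invariant $1$-forms. So $\omega_F$ is positive and determined by $\omega$. Likewise, averaging \eqref{form} over $\mathcal T$ and restricting to $\ug$ returns $h$.
\end{proof}

A compact Lie group with a left-invariant complex structure has the form $G\times_TU$, where $U$ is a maximal torus \cite{Pit}. The following makes \cite[Remark 1.1]{LM} explicit.

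\begin{corollary}\label{left}
The left-invariant pluriclosed metrics on a compact Lie group are the positive forms given on $(1,0)$-vectors by
$$
g(V,\bar W)=g_h(V,\bar W)+\im\kil_\ggo(X,[V,\bar W]),
$$
for a unique admissible $h$ and a unique $X\in\ggo$. Such a metric is $\Ad(T)$-invariant if and only if $X\in\tg$. In that case $x_\alpha=z_i-\im\alpha(X)$ for each positive root $\alpha$ of the $i$-th simple factor.
\end{corollary}

\begin{proof}
Average $a$ over left translations. Up to a closed form, it becomes $\kil_\ggo(X,\cdot)$. The brackets $[V,\bar W]$ span $\ggo^c$, because no root vanishes on $\ug^{1,0}$. So $X$ is unique, which gives the criterion for invariance. For the last formula, take root vectors $E_{\pm\alpha}$ with $\kil_\ggo(E_\alpha,E_{-\alpha})=1$, so that $x_\alpha=-g(E_\alpha,E_{-\alpha})$.
\end{proof}

\section{Pluriclosed flow}\label{flow}

Let $g=g(t)$ be the solution starting at \eqref{form}, and let $n=\dim_\CC M$. The notation and evolution equations are collected in \S\ref{app}.

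The forms $\hat\omega_t:=\omega_F-t\rho_F+\omega_h$ solve the flow on $[0,t_*)$. Their torsion $\hat\tau$, Lee form $\hat\theta$ and Chern-Ricci form $\hat\rho$ do not depend on $t$. The tensors $\hat\tau$, $\hat\theta$ and $\hat\rho-\rho_F$ are pulled back from $N$. Being invariant, $\hat\theta$ is a combination of the $\vartheta^j$, so $\p\hat\theta=0$. We set
$$
\hat g:=\hat g_0,\qquad v:=\log\frac{\det g}{\det\hat g_t},\qquad w:=\tr_g\hat g .
$$
By \eqref{logdet},
\begin{equation}\label{v}
\square v=|\tau|^2-\tr_g\hat\rho-\kappa(t),\qquad \kappa(t):=\p_t\log\det\hat g_t .
\end{equation}

Choose a $(1,0)$-form $\xi(0)$ with $g(0)=\hat g+D\xi(0)$, and let $\dot\xi=\frac12\p v-\theta+\hat\theta$. Then \eqref{pf} gives $g=\hat g_t+D\xi$, and $\beta:=\p\xi$ satisfies
\begin{equation}\label{beta}
\p_{\bar l}\beta_{ik}=\tau_{ik\bar l}-\hat\tau_{ik\bar l},\qquad \dot\beta=-\p\theta .
\end{equation}
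Let $\phi$ be the solution to $\square\phi=|\tau|^2$ with $\phi(0)=0$.

\begin{lemma}\label{upper}
For each $t_1<t_*$ there is a constant $C$ such that, for all $t\leq t_1$ at which the solution exists,
\begin{equation}\label{hyp}
g\leq C\hat g,\qquad \tr_gg_h\leq C,\qquad |\beta|\leq C,\qquad 0\leq\phi\leq C.
\end{equation}
If $N$ is a point, then the last two bounds do not depend on $t_1$.
\end{lemma}

\begin{proof}
Take a basis of $\kg_F\oplus\ggo\oplus\ag$, orthonormal for an invariant inner product. Each element gives a holomorphic vector field $X$ on $P$ and a form $\hat\mu$ as in Lemma \ref{split}, with $\hat\mu=0$ for $\kg_F$. By \eqref{beta}, Lemma \ref{evol}(ii) applies to $X$ and $\mu:=\hat\mu+\iota_X\beta$. The sum $\Sigma$ of $|X|^2+|\mu|^2$ over the basis is $\Gamma$-invariant and positive, and
\begin{equation}\label{Sigma}
\square\log\Sigma\leq0 .
\end{equation}
So $\Sigma\leq C$. Since the fields $X$ span $T^{1,0}$, we get $g\leq C\hat g$. By Lemma \ref{split}(iii), any unit $(1,0)$-covector of $N$ is the value of $\mu$ for a unit $X_0$ whose field $X$ vanishes at the given point. This gives $\tr_gg_h\leq C$.

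Let $\pi:P\to N$ be the projection. As $d\pi$ is bounded, we have $|\hat\tau|\leq C$ and $|\nabla\hat\tau|\leq C(1+|\nabla d\pi|)$. Parts (i) and (iii) of Lemma \ref{evol} yield
$$
\square(|\beta|^2+\tr_gg_h)\leq-\tfrac12|\tau|^2+C(1+|\beta|^2).
$$
The maximum principle first bounds $|\beta|$ and then, after adding $\frac12\phi$, bounds $\phi$. If $N$ is a point, we simply have $\square(|\beta|^2+\phi)\leq0$.
\end{proof}

For the lower bound we split $\xi$ into a $1$-form and a function, an idea due to Streets \cite{Str1,Str2}. A {\it gauge} on a time interval is a complex function $f$ with
$$
\square f=\tfrac12v-g^{k\bar l}\p_{\bar l}\xi_k .
$$
Its initial value is arbitrary, and averages of gauges are gauges. We put $b:=\xi-\p f$ and $\chi:=2\Rea f$, so that
\begin{equation}\label{chi}
g=\hat g_t+Db+\p\pb\chi,\qquad \square\chi=v-n+\tr_g\hat g_t .
\end{equation}
Since $\dot f=\frac12v-g^{k\bar l}\p_{\bar l}b_k$ and $\p b=\beta$, Lemma \ref{evol}(iv) applies with $\zeta_i=\hat\theta_i-g^{k\bar l}\hat\tau_{ik\bar l}$. Hence
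\begin{equation}\label{b}
\square|b|^2\leq2|\zeta||b|,
\end{equation}
where $\zeta$ is bounded under \eqref{hyp} and vanishes if $N$ is a point.

We also need a volume comparison. Let $\Omega$ be a real $2$-form in complex dimension $d$ with $\Omega^{1,1}=\omega>0$ and $|\Omega^{2,0}|_\omega\leq C$. Expanding $\Omega^d$ by types gives nonnegative terms, so
\begin{equation}\label{vol}
\omega^d\leq\Omega^d\leq C'\omega^d,
\end{equation}
with equality on the left only where $\Omega^{2,0}=0$.

\begin{lemma}\label{lower}
Let $t_0<t_1<t_*$. Suppose that on $[t_0,t_1)$ the bounds \eqref{hyp} hold for some solution $\phi$ to $\square\phi=|\tau|^2$, and that some gauge has $|b|\leq C$. Then $(t-t_0)\log w\leq C'$, where $C'$ depends only on $C$, $t_1$ and $\hat g$.
\end{lemma}

\begin{proof}
Since $g\leq C\hat g$, the function $v$ is bounded above and $|b|_{\hat g}$ is bounded. Taking the $\hat g$-trace in \eqref{chi} shows that $\Delta_{\hat g}\chi$ is bounded in $W^{-1,p}$ for every $p<\infty$. The kernel of $\Delta_{\hat g}$ consists of the constants, so elliptic estimates bound the oscillation of $\chi$ at each time. After adding a constant to $f$, we have $|\chi(t_0)|\leq C$.

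Choose $A$ with $A\rho_F\geq\omega_F$. By \eqref{v}, \eqref{chi} and the bound on $\tr_gg_h$,
$$
\square\big(\chi+A(v-\phi)\big)=v-n+\tr_g(\hat g_t-A\hat\rho)-A\kappa\leq C .
$$
Hence $\chi+Av\leq C$.

On a slice $F\times\{y\}$, the form $\omega$ is the $(1,1)$-part of the closed form $\omega_F-t\rho_F+d(\im\bar\xi-\im\xi)$, whose $(2,0)$-part is $-\im\beta$. By \eqref{vol}, the volume of the slice is bounded below. The quotient metric on $TN$ is bounded below as well, because $\tr_gg_h\leq C$. So at each time there is a point with $v\geq-C$. There $\chi\leq C$, and the oscillation bound gives $\chi\leq C$ everywhere.

Let $t'=t-t_0$ and $\Psi:=\chi+\varepsilon t'v$, which is bounded above. For small $\varepsilon>0$, using $v\geq-n\log w-C$, we obtain
$$
\square\Psi\geq(1+\varepsilon)v+\tr_g(\hat g_t-\varepsilon t'\hat\rho)-C\geq cw-C
$$
with $c>0$. Lemma \ref{evol}(i) gives $\square\log w\leq Cw$. Therefore $\square(t'\log w-A'\Psi)\leq C$ for $A'$ large, and the maximum principle finishes the proof.
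\end{proof}

Higher derivatives are controlled by \cite[Theorem 1.7]{Str1} and \cite[Theorem 1.1]{JS}:
\begin{itemize}
\item[(R)] If $C^{-1}\hat g\leq g\leq C\hat g$ and $|\beta|\leq C$ on a time interval, then all derivatives of $g$ are bounded in terms of $C$, $\hat g$ and the time elapsed since the start of the interval.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{B}]
The Aeppli class predicted at time $t$ is that of $\hat\omega_t$. By averaging on a slice, as in the proof of Theorem \ref{A}, it contains a metric exactly when $t<t_*$. So $t_*$ is the conjectured time, and the solution does not exist beyond it.

Suppose that the maximal time is $t_1<t_*$. Lemma \ref{upper} gives \eqref{hyp}, and by \eqref{b} the gauge with $f(0)=0$ has $|b|$ bounded. Lemma \ref{lower} then bounds $g$ from below near $t_1$. By (R) the solution extends past $t_1$, a contradiction.

If $F$ is a point, then $\p\omega(0)-\p\omega_h$ is $\pb$-exact, and convergence follows from result (b) in the introduction.
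\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
On a Bismut flat manifold, lift the flow to the cover given by Lemma \ref{flat}. There $F$ is a point, so the lifted flow converges and its limit descends. A pluriclosed metric with $\rho^B=0$ is a stationary solution. This forces $F$ to be a point, and the metric equals its Bismut flat limit.
\end{proof}

\section{Convergence on flag manifolds}

In this section $M=F$ and, after scaling, $\omega_F=\rho_F=:\hat\omega$. Thus $t_*=1$ and $\hat g_t=(1-t)\hat g$. We pass to
$$
s=-\log(1-t),\qquad \tilde g=\frac{g}{1-t},\qquad \tilde\square=(1-t)\square=\p_s-\Delta_{\tilde g}.
$$
Let $dV_0$ be the probability measure proportional to $\hat\omega^n$, and let $dV=e^vdV_0$ be the corresponding volume form of $\tilde g$. By Lemma \ref{upper}, $|\beta|$ and $\phi$ are bounded for all $s$. So \eqref{vol} gives
\begin{equation}\label{mass}
0<c\leq\int dV\leq1,
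\end{equation}
with $\int dV=1$ only if $\beta=0$. By \eqref{v}, the function $\varphi:=\phi-v$ satisfies
\begin{equation}\label{varphi}
\tilde\square\varphi=\tr_{\tilde g}\hat g-n .
\end{equation}

For $\omega_\psi=\hat\omega+\im\p\pb\psi>0$, let $\MA(\psi)$ be the probability measure proportional to $\omega_\psi^n$. Let $\eca$ be the functional with differential $\MA$ and $\eca(0)=0$. It is concave, so $\int\psi\MA(\psi)\leq\eca(\psi)$. The Aubin and Ding functionals are
$$
\jca(\psi)=\int\psi\,dV_0-\eca(\psi)\geq0,\qquad \dca(\psi)=-\eca(\psi)-\log\int e^{-\psi}dV_0 .
$$
An automorphism $\sigma\in\Aut^0(F)$ acts on potentials by $e^{-\psi_\sigma}dV_0=\sigma^*(e^{-\psi}dV_0)$, so that $\omega_{\psi_\sigma}=\sigma^*\omega_\psi$. Besides the theorems of Aubin and Yau \cite{Yau}, we use two facts.
\begin{itemize}
\item[(K1)] Since $F$ is K\"ahler-Einstein, $\dca(\psi)\geq\delta\inf_\sigma\jca(\psi_\sigma)-C$ for some $\delta,C>0$ \cite[Theorem 7.1]{DR}. In particular, $\dca$ is bounded below.
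\item[(K2)] $\int e^{-2(\psi-\sup\psi)}dV_0$ is bounded on each sublevel set of $\jca$ \cite[Theorem 1.1]{BB}.
\end{itemize}

As in \cite{Per}, a {\it conjugate solution} on $[0,s_*]$ is a family $\nu_s$ of smooth positive probability measures such that
$$
\frac{d}{ds}\int u\,d\nu_s=\int\tilde\square u\,d\nu_s\qquad\mbox{for all smooth } u(x,s).
$$
This is a linear backward parabolic equation, so $\nu_{s_*}$ can be prescribed freely. We write
$$
\Ent(\nu)=\int\log\frac{d\nu}{dV_0}\,d\nu\geq0,\qquad \hca(s)=\int\log\frac{d\nu_s}{dV}\,d\nu_s=\Ent(\nu_s)-\int v\,d\nu_s .
$$
Jensen's inequality gives
\begin{equation}\label{jensen}
\int u\,d\nu\leq\Ent(\nu)+\log\int e^u\,dV_0 ,
\end{equation}
and in particular $\hca\geq-\log\int dV\geq0$.

Let $\psi_s$ be the solution to $\MA(\psi_s)=\nu_s$ with $\eca(\psi_s)=0$. It is smooth in $s$ by the implicit function theorem. We define
$$
\gca(s):=\int(\psi_s-\varphi)\,d\nu_s .
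$$
Up to the term $\int\phi\,d\nu_s$, this is the free energy of $\nu_s$ in the sense of \cite{Ber1}, minus $\hca(s)$.

\begin{lemma}\label{mono}
There is a constant $C$, independent of $s_*$ and of the conjugate solution, such that $\gca\leq C$ on $[0,s_*]$ and, if $s_*\geq1$,
$$
\int_0^{s_*-1}\hca\,ds\leq C.
$$
\end{lemma}

\begin{proof}
Differentiating $\eca(\psi_s)=0$ gives $\int\p_s\psi_s\,d\nu_s=0$. By \eqref{varphi} and the inequalities of the means and of Jensen,
\begin{equation}\label{G}
\gca'=n-\int\tr_{\tilde g}\omega_{\psi_s}\,d\nu_s\leq n-n\int\Big(\frac{d\nu_s}{dV}\Big)^{1/n}d\nu_s\leq n(1-e^{\hca/n})\leq-\hca\leq0 .
\end{equation}
Since $\int\psi_0\,d\nu_0\leq\eca(\psi_0)=0$, we have $\gca\leq\gca(0)\leq\sup(-\varphi(0))$.

On the other hand, \eqref{jensen} with $u=-\psi_s$ and (K1) give
$$
\gca=\int\psi_s\,d\nu_s+\Ent(\nu_s)-\hca-\int\phi\,d\nu_s\geq\dca(\psi_s)-\hca-\sup\phi\geq-\hca-C_0 .
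$$
So $y:=-\gca-C_0$ is at most $\hca$, and \eqref{G} implies $y'\geq n(e^{y/n}-1)$. The function $z=1-e^{-y/n}<1$ then satisfies $z'\geq z$. Hence $z(s_*-1)\leq e^{-1}$, which bounds $\gca(s_*-1)$ from below. Now integrate $\hca\leq-\gca'$.
\end{proof}

\begin{lemma}\label{bounds}
For every $s_0\geq0$ there is $\sigma\in\Aut^0(F)$ such that the metrics $\sigma^*\tilde g(s_0+s)$, $7\leq s\leq8$, are equivalent to $\hat g$ and bounded in every $C^k$, with constants independent of $s_0$.
\end{lemma}

\begin{proof}
{\it Step 1: the choice of $\sigma$.} Following \cite{Ber2}, we solve $\MA(\psi)=e^{q(\psi-\varphi)}dV_0$, where $\varphi=\varphi(s_0)$ and $q>0$. At a maximum of $\psi-\varphi$ we have $\omega_\psi\leq\hat\omega+\im\p\pb\varphi$. So $\psi\leq\varphi+1$ if $q$ is large enough. For the conjugate solution with $\nu_{s_0}=\MA(\psi)$,
$$
C\geq\gca(s_0)=q^{-1}\Ent(\nu_{s_0})-\eca(\psi)\geq-\eca(\psi).
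$$
Also $\int e^{-\psi}dV_0\geq e^{-1}\int e^{-\phi}dV\geq c$ by \eqref{mass}. Thus $\dca(\psi)\leq C$, and the lower bound on $\dca$ gives $\int e^{-\psi}dV_0\leq C$. By (K1), there is $\sigma$ with $\jca(\psi_\sigma)\leq C$. Since $\int e^{-\psi_\sigma}dV_0\in[c,C]$, (K2) bounds first $|\sup\psi_\sigma|$ and then $\int e^{-2\psi_\sigma}dV_0$.

We now replace $\tilde g(s)$ by $\sigma^*\tilde g(s_0+s)$ and $\psi$ by $\psi_\sigma$. This is the normalization of another solution with $\omega_F=\hat\omega$. We pull back $\phi$, and then $e^{-\varphi}dV_0$ is pulled back too. The form $\beta$ is determined by \eqref{beta}, because $h^{2,0}(F)=0$. So the bounds on $|\beta|$, $\phi$ and $\int\hca\,ds$ are unchanged. We work on $0\leq s\leq9$, where $g$ and $\tilde g$ are uniformly equivalent.

By \eqref{varphi}, $\tilde\square(\varphi-\psi)=\tr_{\tilde g}\omega_\psi-n\geq-n$. Hence $\varphi\geq\psi-C$ and $\int e^{2v}dV_0\leq C$ on $[0,9]$. Taking $u=2v$ in \eqref{jensen} gives $\int v\,d\nu_s\leq\hca(s)+C$, that is,
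\begin{equation}\label{ent}
\Ent(\nu_s)\leq2\hca(s)+C
\end{equation}
for every conjugate solution.

{\it Step 2: the upper bound.} The function $\Sigma$ in \eqref{Sigma} is comparable to $\tr_{\hat g}g$, because $|\beta|\leq C$. The integral of $\tr_{\hat g}g$ is fixed by the Aeppli class, so $\int\Sigma\,dV_0\leq C$. Given a conjugate solution with $s_*\in[2,9]$, Lemma \ref{mono} provides $s\in[0,1]$ with $\hca(s)\leq C$. By \eqref{Sigma}, \eqref{jensen} and \eqref{ent},
$$
\int\log\Sigma\,d\nu_{s_*}\leq\int\log\Sigma\,d\nu_s\leq\Ent(\nu_s)+\log\int\Sigma\,dV_0\leq C .
$$
Since $\nu_{s_*}$ is arbitrary, $g\leq C\hat g$ on $[2,9]$. In particular $v\leq C$ there.

{\it Step 3: the lower bound.} Given a conjugate solution with $s_*\in[5,9]$, choose $s'\in[3,4]$ with $\hca(s')\leq C$. We have $\varphi(2)\geq-C$, and $\int\varphi\,d\nu_{s'}\leq C+\hca(s')$ because $\Ent\geq0$. Integrating \eqref{varphi} from $2$ to $s'$ gives
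\begin{equation}\label{wint}
\int_2^3\int w\,d\nu_r\,dr\leq C .
\end{equation}

For $r\in[2,3]$, Step 2 gives $|\beta(r)|_{\hat g}\leq C$. Hodge theory for $\hat g$ provides the solution $b^r$ to $\p b^r=\beta(r)$ of least $L^2$ norm. It is bounded in every $W^{1,p}$, so $|b^r|_{\hat g}\leq C$ and $|b^r|_g^2\leq Cw$. As $h^{0,1}(F)=0$, we can write $\xi(r)-b^r=\p f^r$ with $f^r$ of mean zero. Extend $f^r$ to later times as a gauge, and let $f=\int_2^3f^rdr$, a gauge on $[3,9]$. By convexity, \eqref{b} with $\zeta=0$, and \eqref{wint}, its $1$-form $b$ satisfies
$$
\int|b|^2d\nu_{s_*}\leq\int_2^3\int|b^r|_g^2\,d\nu_r\,dr\leq C .
$$
Thus $|b|\leq C$ on $[5,9]$. Lemma \ref{lower} gives $g\geq c\hat g$ on $[6,9)$, and (R) concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
We first identify the limits. Letting $s_*\to\infty$ and using interior parabolic estimates, we obtain a conjugate solution on $[0,\infty)$. By Lemma \ref{mono}, it has $\int_0^\infty\hca\,ds<\infty$.

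Take any sequence $s_0\to\infty$. A subsequence of the flows in Lemma \ref{bounds} converges smoothly on $[7,8]$ to a normalized solution $g_\infty$. Since $\hca\geq-\log\int dV\geq0$, the limit has $\int dV_\infty=1$. So its $\beta$ vanishes and $g_\infty$ is K\"ahler. By Pinsker's inequality, the pulled back measures $\nu_s$ converge to $dV_\infty$ in $L^1$ of space-time. Therefore $dV_\infty$ is a conjugate solution for $g_\infty$.

For a K\"ahler metric $\int\Delta u\,dV_\infty=0$, so $dV_\infty$ does not depend on $s$. This says that the scalar curvature is constant, and hence $g_\infty$ is a stationary K\"ahler-Einstein metric. By \cite{BM}, it lies in the $\Aut^0(F)$-orbit of $\hat g$. We conclude that there are $\sigma_j\in\Aut^0(F)$ such that
$$
k_j(s):=\sigma_j^*\tilde g(j+s)-\hat g\longrightarrow0\qquad\mbox{in } C^\infty(F\times[0,1]).
$$

It remains to control the $\sigma_j$. All the $k_j$ lie in the image of $D$. By \eqref{pf} and \eqref{ident}, the linearization of the normalized flow at $\hat g$ sends $D\xi$ to $D(\nabla_l\nabla_{\bar l}\xi+\xi)$. On this image it is therefore $1-\Delta_{\pb}$, where $\Delta_{\pb}$ is the Dolbeault Laplacian. Bochner's formula reads
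$$
\int|\bar\nabla\xi|^2=\int|\nabla\xi|^2+\int|\xi|^2,
$$
and $\nabla\xi=0$ means that $\bar\xi$ is dual to a holomorphic vector field. So the linearization is nonpositive, and its kernel is the tangent space $\nca$ to the orbit of $\hat g$. On $\nca^\perp$ it is at most $-\lambda<0$.

By Matsushima's theorem, $\Aut^0(F)$ is the complexification of the connected isometry group of $\hat g$. Thus $X\mapsto\mathcal L_{JX}\hat g$ is an isomorphism from the Killing fields onto $\nca$. Using the implicit function theorem, we adjust $\sigma_j$ for large $j$ so that $k_j(0)\perp\nca$ in $L^2$. The nonlinear terms in the equation for $k_j$ are $O(\|k_j\|_{C^2}^2)$, which is $O(\|k_j\|^{3/2})$ in terms of the $L^2$ norm by interpolation. Gronwall's inequality and Duhamel's formula give
$$
\sup_{[0,1]}\|k_j\|\leq2\|k_j(0)\|,\qquad \|k_j(1)\|\leq(e^{-\lambda}+o(1))\|k_j(0)\| .
$$

We have $(\sigma_j^{-1}\sigma_{j+1})^*\hat g\to\hat g$ uniformly. After composing each $\sigma_{j+1}$ with an isometry, we can assume that $\sigma_{j+1}=\sigma_j\exp(JX_j)$ for Killing fields $X_j\to0$. Then
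$$
k_{j+1}(0)=k_j(1)+\mathcal L_{JX_j}\hat g+o(|X_j|).
$$
Projecting onto $\nca$ and $\nca^\perp$ gives $|X_j|\leq C\|k_j(1)\|$ and $\|k_{j+1}(0)\|\leq(1+o(1))\|k_j(1)\|$. So $\|k_j\|$ and $|X_j|$ decay geometrically, and $\sigma_j$ converges to some $\sigma_\infty$. By interpolation, $\sigma_\infty^*\tilde g(s)\to\hat g$ exponentially in every $C^k$.

Finally, if $b_2(F)=1$, then every $\omega_F$ is a multiple of $\rho_F$.
\end{proof}

\section{Appendix: Evolution equations}\label{app}

We write $\omega=\im g_{i\bar j}dz^i\wedge d\bar z^j$ and denote by $\nabla$, $\bar\nabla$ the two parts of the Chern connection, with $\Gamma^k_{ij}=g^{k\bar l}\p_ig_{j\bar l}$. We set
$$
\tau_{ik\bar l}=\p_ig_{k\bar l}-\p_kg_{i\bar l},\qquad \theta_i=\tau^k_{ik},\qquad (D\xi)_{i\bar j}=\p_{\bar j}\xi_i+\p_i\bar\xi_j,
$$
$$
\Delta_g=g^{i\bar j}\p_i\p_{\bar j},\qquad \square=\p_t-\Delta_g .
$$
The tensor $D\xi$ corresponds to the form $(da)^{1,1}$ with $a=\im\bar\xi-\im\xi$, and $\p\pb u$ stands for $\p_i\p_{\bar j}u$. Norms are taken with $g$, and repeated indices without $g^{-1}$ refer to a unitary frame.

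For pluriclosed metrics the flow has the two forms (see \cite{ST1,ST2})
\begin{equation}\label{pf}
\dot g=\p\pb\log\det g-D\theta=-S+Q,
\end{equation}
where $S_{k\bar l}=g^{i\bar j}R_{i\bar jk\bar l}$ is the second Chern-Ricci curvature and $Q_{i\bar j}=\tau^l_{ik}\overline{\tau^l_{jk}}$. The trace of the second form is
\begin{equation}\label{logdet}
\square\log\det g=|\tau|^2 .
\end{equation}
Contracting $\p\p\omega=0$ gives $\nabla_l\tau^l_{ik}=-(\p\theta)_{ik}$. From $\p_ig^{k\bar l}=-\Gamma^k_{ip}g^{p\bar l}$ we get, for any $(1,0)$-form $b$,
\begin{equation}\label{ident}
\p_i(g^{k\bar l}\p_{\bar l}b_k)-g^{k\bar l}\p_{\bar l}(\p b)_{ik}=\nabla_l\nabla_{\bar l}b_i-\tau^k_{ip}\nabla_{\bar p}b_k .
\end{equation}

Commuting derivatives in $\Delta_g|\mu|^2$ produces a term in $S$, which cancels the one in $\dot g$. So for a time-dependent $(1,0)$-form $\mu$,
\begin{equation}\label{boch}
\square|\mu|^2=-|\nabla\mu|^2-|\bar\nabla\mu|^2-\sum_{i,l}|\tau^l_{ik}\bar\mu_k|^2+2\Rea\la\dot\mu-\nabla_l\nabla_{\bar l}\mu,\mu\ra .
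\end{equation}
The same formula holds for $(2,0)$-forms, with one such torsion term for each index. For a fixed holomorphic vector field, $\square|X|^2=-|\nabla X|^2+Q(X,\bar X)$.

The next estimates are versions of those in \cite{Str1,GJS}.

\begin{lemma}\label{evol}
The following hold along the pluriclosed flow.
\begin{enumerate}[{\rm (i)}]
\item If $\pi$ is a holomorphic map to a fixed Hermitian manifold of bounded Chern curvature and $u=|d\pi|^2$, then $\square u\leq-|\nabla d\pi|^2+Cu^2$. Where $u>0$, also $\square\log u\leq Cu$.
\item Let $\Sigma>0$ be a finite sum of terms $|X|^2+|\mu|^2$, where $X$ is a fixed holomorphic vector field, $\p_{\bar l}\mu_k=X^i\tau_{ik\bar l}$ and $\dot\mu=-\iota_X\p\theta$. Then $\square\log\Sigma\leq0$.
\item If $\beta$ satisfies \eqref{beta}, then $\square|\beta|^2\leq-|\tau-\hat\tau|^2+C|\beta||\nabla\hat\tau|$.
\item If $\dot b$ equals the left side of \eqref{ident} plus $\zeta$, then $\square|b|^2\leq2|\zeta||b|$.
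\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply \eqref{boch} to the holomorphic bundle-valued form $d\pi$. The curvature of the target contributes at most $Cu^2$. For the logarithm, use $|\p u|^2\leq u|\nabla d\pi|^2$.

(ii) We have $|\bar\nabla\mu|^2=Q(X,\bar X)$ and $\dot\mu_k-\nabla_l\nabla_{\bar l}\mu_k=-\nabla_lX^i\,\tau^l_{ik}$. With $W^i_l:=\nabla_lX^i+\overline{\tau^l_{ik}}\mu_k$, formula \eqref{boch} gives
$$
\square(|X|^2+|\mu|^2)=-|W|^2-|\nabla\mu|^2,\qquad \p_l(|X|^2+|\mu|^2)=\la W_l,X\ra+\la\nabla_l\mu,\mu\ra .
$$
By Cauchy-Schwarz, $|\p\Sigma|^2\leq-\Sigma\,\square\Sigma$, which is the claim.

(iii) Here $\bar\nabla\beta=\tau-\hat\tau$ and $\dot\beta_{ik}-\nabla_l\nabla_{\bar l}\beta_{ik}=\nabla_l\hat\tau_{ik\bar l}$. Insert these in \eqref{boch}.

(iv) By \eqref{ident}, the torsion terms in \eqref{boch} complete a square:
$$
\square|b|^2=-|\nabla b|^2-\sum_{k,p}\big|\nabla_{\bar p}b_k+\overline{\tau^k_{ip}}b_i\big|^2+2\Rea\la\zeta,b\ra . \qedhere
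$$
\end{proof}

\end{document}
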